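\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\setenumerate[0]{wide,label=\textnormal{(\alph*)}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\calG}{\mathcal{G}}
\allowdisplaybreaks

\begin{document}
\title[Existence and uniqueness of all Hunter profiles]{Existence and uniqueness of all Hunter implosion profiles for the isothermal Euler-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hunter found numerically a sequence of smooth self-similar implosions of an isothermal self-gravitating gas, and Sandine constructed those of sufficiently large index. We prove that for every $k\geq1$ there is exactly one Hunter solution of index $k$. This includes the first Hunter solution, which is expected to govern Newtonian critical collapse. We also show that the radial linearization about the $k$th solution has exactly $k+1$ eigenvalues with real part at least $1$, and that $0$ is not an eigenvalue. The proof is a shooting argument with explicit barriers and is not computer-assisted.
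\end{abstract}

\tableofcontents

\section{Introduction}
Consider a radially symmetric isothermal gas in $\mathbb R^3$, with density $\varrho(t,R)>0$ and radial velocity $U(t,R)$, moving under its own gravity. When the sound speed is $1$ and the gravitational constant is $(2\pi)^{-1}$, it obeys the Euler-Poisson system
\[
\partial_t\varrho+R^{-2}\partial_R(R^2\varrho U)=0,\qquad
\partial_tU+U\partial_RU+\frac{\partial_R\varrho}{\varrho}+\frac{2}{R^2}\int_0^R\varrho\,\bar R^2\,d\bar R=0.
\]
The subject of this paper is a family of self-similar solutions whose central density becomes infinite at $t=0$. Subsection \ref{sec:statement} contains the profile equations, the earlier results and our theorems. Subsection \ref{sec:wave} relates the method to work on semilinear wave equations, and Subsection \ref{sec:outline} sketches the proof.

\subsection{Derivation of the equations and statement of the theorems}\label{sec:statement}
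Set $s=-\log(-t)$, $y=R/(-t)$, $\varrho=t^{-2}\rho(s,y)$ and $U=u(s,y)$. With $v=y+u$ and $'=\partial_y$, the system becomes
\begin{equation}\label{sim}
\partial_s\rho-\rho+y^{-2}(y^2\rho v)'=0,\qquad
\partial_su+vu'+\frac{\rho'}{\rho}+\frac2{y^2}\int_0^y\rho\,\bar y^2\,d\bar y=0.
\end{equation}
Self-similar solutions are the steady states of \eqref{sim}. For these the integral equals $y^2\rho v$, so that
\begin{equation}\label{ode}
v\rho'+\rho u'+\frac{2\rho v}{y}=0,\qquad \frac{\rho'}{\rho}+vu'+2\rho v=0.
\end{equation}
Regularity at the center requires
\begin{equation}\label{origin}
\rho(0)=a>0,\qquad u(0)=0,\qquad u'(0)=-\tfrac23.
\end{equation}
The system \eqref{ode} degenerates at \emph{sonic points}, where $v^2=1$. A $C^1$ solution can cross $v=1$ at $y_*$ with one of two first order expansions, named after Larson-Penston and Hunter. The Hunter expansion is
\begin{equation}\label{hunter}
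\rho(y_*)=\frac1{y_*},\qquad \rho'(y_*)=\frac{y_*-3}{y_*^2},\qquad u(y_*)=1-y_*,\qquad u'(y_*)=\frac1{y_*}-1.
\end{equation}
The Friedman solution $(\frac13,-\frac23y)$ and the singular far-field solution $(y^{-2},0)$ are explicit.

\begin{defin}
A \emph{Hunter solution} is a $C^1$ solution of \eqref{ode}, \eqref{origin} with $\rho>0$ on an interval $[0,y_*]$, $0<y_*<2$, whose only sonic point is $y_*$ and which satisfies \eqref{hunter}. Its \emph{index} is the number of zeros of $u$ in $(0,y_*)$.
\end{defin}

Larson \cite{larson} and Penston \cite{penston} computed a profile whose velocity does not change sign. Guo, Had\v zi\'c and Jang \cite{ghj} proved that it exists, and together with Schrecker they proved its nonlinear stability in radial symmetry \cite{ghjs}. Hunter \cite{hunter} found further profiles numerically, one for each index $k\geq 1$. The computations in \cite{hn,mh} indicate that the $k$th has $k$ unstable modes besides the one due to time translation. The first Hunter solution is therefore expected to be the critical solution of Newtonian collapse \cite{mh,hms}; see \cite{cp} for a recent survey.

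The closest rigorous result is due to Sandine \cite{sandine}, who adapted a gluing method of Collot, Rapha\"el and Szeftel \cite{crs} to construct Hunter solutions for all $k\geq N$, with $N$ large and not explicit. The sequel \cite{sandine2} extends this to polytropic gases, again for large index, and records the isothermal problem for small $k$, in particular $k=1$, as open. Neither paper addresses uniqueness. We settle both questions.

\begin{thm}\label{main}
For every $k\geq1$ there is exactly one Hunter solution $(\rho_k,u_k)$ of index $k$, and there are no other Hunter solutions. They have the following properties.
\begin{enumerate}
\item Each extends uniquely to a $C^1$ solution on $[0,\infty)$. The extension is real analytic, $\rho_k>0$, and $y_*$ is its only sonic point. We have $y_*\in(\frac12,1)$ for odd $k$ and $y_*\in(1,\frac32)$ for even $k$.
\item On $(0,\infty)$ the density $\rho_k$ meets $y^{-2}$ exactly $k+1$ times, and $u_k$ has exactly $k$ zeros. Both $y^2\rho_k$ and $u_k$ have finite nonzero limits as $y\to\infty$.
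\item The central densities $\rho_k(0)$ increase strictly to $\infty$.
\end{enumerate}
\end{thm}

By uniqueness, for $k\geq N$ these are the solutions of \cite{sandine}. Call $\lambda\in\mathbb C$ an \emph{eigenvalue} if the linearization of \eqref{sim} about $(\rho_k,u_k)$ has a nonzero solution $e^{\lambda s}(\delta\rho(y),\delta u(y))$ with $\delta\rho,\delta u\in C^\infty([0,\infty))$ and $\delta u(0)=0$. Time translation gives the eigenvalue $1$.

\begin{thm}\label{modes}
For every $k\geq1$ there are exactly $k+1$ eigenvalues with $\Re\lambda\geq1$, namely $1$ and $k$ real numbers greater than $2$. Each has a one-dimensional eigenspace. Moreover, $0$ is not an eigenvalue.
\end{thm}

The numerics suggest that no eigenvalue lies in the strip $0\leq\Re\lambda<1$. We prove this only for $\lambda=0$. For the Larson-Penston solution the same strip is treated in \cite{ghjs} with the help of interval arithmetic.

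\subsection{Comparison with focusing semilinear wave equations}\label{sec:wave}
Bizo\'n, Maison and Wasserman \cite{bmw} constructed self-similar solutions of every nodal index for energy-supercritical equations $\partial_t^2\phi-\Delta\phi=\phi^p$ on $\mathbb R^3$; see \cite{dd} for higher dimensions. They count rotations about the singular static solution and control the amplitude with a Lyapunov function. We borrow both ideas. The analogy between the two problems is pointed out in \cite{sandine2}. Counting unstable modes through the zeros of the time translation mode is also familiar for wave equations; see \cite{bbmw}.

For the wave equation the light cone is fixed, whereas the sonic point of \eqref{ode} moves with the solution. As Whitworth and Summers \cite{ws} observed, it is a saddle for $y_*<1$ and a node for $y_*>1$. A solution may also reach $v=1$ with infinite slope. After passing close to a saddle, a solution could in principle perform many more rotations, and a shooting argument would then skip some indices. Excluding this needs quantitative information.

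\subsection{Proof outline}\label{sec:outline}
We shoot from the origin with parameter $a$ and stop when $v=1$. Let $m=y\rho v$ be the enclosed mass divided by the radius, and let $n(a)$ count the zeros of $m-1$. Then $n(\frac13)=0$, and $n(a)\to\infty$ as $a\to\infty$.

A Lyapunov function shows that $m>\frac67$ after the first of these zeros. This bound produces a trapping region, which captures every solution that passes close to a saddle. It follows that $n$ never jumps by more than one. Jumps between positive values occur only at Hunter solutions, and this gives existence.

For uniqueness we show that $n$ jumps \emph{upward} at every Hunter solution. The direction of the jump is determined by the Pr\"ufer angle of the derivative of the solution with respect to $a$. We estimate this angle with three barriers built from the solution itself.

Section \ref{sec:shoot} sets up the shooting and Section \ref{sec:lin} studies a given Hunter solution. The theorems are proved in Section \ref{sec:proof}. The proofs of the lemmas are deferred to Sections \ref{sec:def2} and \ref{sec:def3}.

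\section{Solving the self-similar equations in the subsonic region}\label{sec:shoot}
\subsection{Choice of variables}
A dot denotes $y\frac{d}{dy}$. We put
\[
p=y^2\rho,\quad m=y\rho v,\quad q=\frac yv,\quad h=q-1=-\frac uv,\quad \nu=1-v^2,\quad w=\frac{\dot p}{p},\quad z=w-h.
\]
Thus $p=mq$ and $(pv)'=(ym)'=p$. In the static limit, $q$ and $2m$ are the classical homology variables of the isothermal sphere \cite{chandra}. The system \eqref{ode} gives
\begin{equation}\label{sys}
\nu w=2(1-m),\qquad \dot m=mh,\qquad \dot q=qz,\qquad \dot u=-vw,\qquad \dot v=v(1-z)=y-vw.
\end{equation}
Differentiating the first relation, we find
\begin{equation}\label{weq}
\dot w=\frac{2v^2w(1-z)-2mh}{\nu}=\frac{2(1-w)z}{\nu}+w(2w-h-2),\qquad \dot z=\dot w-qz.
\end{equation}
So $(q,v,z)$ solves an autonomous system, and
\begin{equation}\label{zzero}
\dot z=h(h-2)\quad\text{wherever } z=0.
\end{equation}
Where $w\neq0$ we also use $r=z/w$ and $\ell=-\log v$. Then $h=w(1-r)$ and
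\begin{equation}\label{req}
\dot r=-1+(1-r)(1-w)\Big(\frac{2r}{\nu}-1\Big),\qquad \dot\ell=z-1.
\end{equation}
Finally, let
\[
V(m)=2(m-1-\log m),\qquad T_0(q)=q-1-\log q,\qquad T=T_0(q)-\tfrac12v^2h^2.
\]
By \eqref{sys}, $\dot V=2(m-1)h$ and $\dot T=\nu wh-h^2$. This gives the Lyapunov function
\begin{equation}\label{lyap}
E=V+T,\qquad \dot E=-h^2.
\end{equation}

\subsection{Solutions near the singular points}
The first lemma is a version of the local theory in \cite{ghj,sandine}, in the form that we need.

\begin{lem}\label{local}
\begin{enumerate}
\item For each $a>0$ there is a unique $C^1$ solution of \eqref{ode}, \eqref{origin} near $0$. It is analytic in $(y,a)$, and $q=3+\frac2{15}(1-3a)y^2+O(y^3)$.
\item For each $y_*\in(0,2)$ there is an analytic solution near $y_*$ which satisfies \eqref{hunter}. Any solution along which $(q,v,z)\to(y_*,1,0)$ as $y\to y_*$ from one side agrees with it on that side. As $y_*$ varies, these solutions locally fill an analytic surface
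\begin{equation}\label{surface}
z=Z(q,v)=(q-1)(1-v)+O((1-v)^2).
\end{equation}
\end{enumerate}
\end{lem}
This is proved in Subsection \ref{pf:local}. Note that \eqref{hunter} says exactly that $(q,v,z)=(y_*,1,0)$ at $y_*$.

\subsection{The counting function}
Let $(0,y_e)$ be the maximal interval on which the solution with parameter $a$ exists and has $0<v<1$. Let $\alpha_1<\alpha_2<\cdots$ be the zeros of $m-1$ in this interval, and $n(a)$ their number. Let $\beta_1<\beta_2<\cdots$ be the zeros of $u$, and put $\beta_0=0$.

\begin{lem}\label{basic}
\begin{enumerate}
\item We have $y_e<\infty$. As $y\to y_e$, $v\to1$ and $m\to m_e\geq1$.
\item The zeros are simple and $\alpha_1<\beta_1<\alpha_2<\beta_2<\cdots$. If $m_e=1$ and $n(a)=k<\infty$, then $u$ has exactly $k$ zeros and $(-1)^k(y_e-1)>0$.
\item If $a\leq\frac13$, then $n(a)=0$ and $y_e\geq3$. If $a>\frac13$, then $z<0$ up to the first zero of $u$, or up to $y_e$ if there is none.
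\item For $y\geq\alpha_1$ we have $m>v$, that is, $w<2/(1+v)$. If $n(a)\geq1$ and $m_e=1$, then $y_e<2$.
\end{enumerate}
\end{lem}

\begin{lem}\label{amp}
For $y\geq\alpha_1$ we have $m>\frac67$ and $q>0.55$. If also $v^2\leq\frac37$, then $q>\frac23$.
\end{lem}

We say that the solution is \emph{trapped} at a point $y\geq\alpha_1$ if
\[
v^2\geq\tfrac37,\qquad h\geq0,\qquad w>0,\qquad r>\tfrac32\ell.
\]
The function $\ell/\nu=-\log(1-\nu)/(2\nu)$ increases with $\nu$, and evaluating it at $\nu=0,\frac47,\frac27$ gives
\begin{equation}\label{ell}
\tfrac12<\ell/\nu<\tfrac34\quad\text{if }0<\nu\leq\tfrac47,\qquad \ell/\nu<\tfrac35\quad\text{if }0<\nu\leq\tfrac27.
\end{equation}

\begin{lem}\label{trap}
Let $y\geq\alpha_1$.
\begin{enumerate}
\item If $v^2\leq\frac37$, then $w<\frac12$ and $\dot v>0$. Hence the condition $v^2\geq\frac37$ persists.
\item A trapped solution remains trapped. It has no further zeros of $m-1$ or $u$, and it is not a Hunter solution.
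\item If $v^2\geq\frac37$ at a zero $\beta_{j}$ with $j$ even, then the solution is trapped there.
\end{enumerate}
\end{lem}

\begin{lem}\label{count}
The function $n$ is finite and lower semicontinuous, and $n(a)\to\infty$ as $a\to\infty$.
\begin{enumerate}
\item A solution is a Hunter solution, with $y_*=y_e$, if and only if $n(a)\geq1$, $m_e=1$ and it is never trapped. Its index is then $n(a)$.
\item Every $a_0>0$ has a neighborhood on which $n\leq n(a_0)+1$. If $n(a_0)\geq1$ and $a_0$ does not give a Hunter solution, then $n$ is constant near $a_0$.
\end{enumerate}
\end{lem}
These four lemmas are proved in Subsections \ref{pf:basic}--\ref{pf:count}.

\section{Analysis of a Hunter solution}\label{sec:lin}
Throughout this section $a_0$ gives a Hunter solution of index $k$, and $h_*=y_*-1$. By Lemma \ref{basic}, $h_*$ has the sign $(-1)^k$.

\subsection{Pointwise bounds and continuation to $[y_*,\infty)$}
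\begin{lem}\label{bounds}
\begin{enumerate}
\item On $(\beta_k,y_*)$ we have $hz>0$.
\item On $[\alpha_1,y_*)$ we have $w<\frac12$. If $w>0$ and $v^2\geq\frac37$ at a point of this interval, then $h\geq0$ and $r\leq\frac98\nu$ there. Moreover $|h_*|<\frac12$.
\item On $(0,y_*)$,
\[
K:=3-2v^2-2z+2v^2h-\frac{v^4w}{m}>0.
\]
\end{enumerate}
\end{lem}

\begin{lem}\label{ext}
The solution extends to $[y_*,\infty)$, with $v>1$ for $y>y_*$. There $|u|$ and $|p-1|$ increase, and $u$ and $p$ have finite nonzero limits at infinity.
\end{lem}
For the proofs, see Subsections \ref{pf:bounds} and \ref{pf:ext}.

\subsection{Properties of the linearized equations}
At $a=a_0$ and fixed $y$, let
\[
X=a\,\partial_a\log m,\qquad Y=a\,\partial_a\log q=-a\,\partial_a\log v.
\]
Then $(X,Y)\to(1,0)$ as $y\to0$, and \eqref{sys} gives
\begin{equation}\label{linsys}
\dot X=qY,\qquad \dot X+\dot Y=a\,\partial_aw=-\frac2\nu(mX+v^2wY).
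\end{equation}

Near $(y_*,1,0)$ we measure the distance from the surface \eqref{surface} by $G=z-Z(q,v)$. By \eqref{sys} and \eqref{weq}, $\nu\dot G$ is an analytic function of $(q,v,z)$. It vanishes where $G=0$, because the surface is invariant. Hence
\begin{equation}\label{Geq}
\dot G=\frac{\Gamma}{\nu}G,\qquad \Gamma\text{ analytic},\qquad \Gamma(y_*,1,0)=2(2-y_*)>0.
\end{equation}
For $y<y_*$ close to $y_*$, the derivative $\calG=a\,\partial_aG$ at $a_0$ is
\begin{equation}\label{calG}
\calG=-\frac2\nu(mX+v^2wY)-(q+qZ_q-vZ_v)Y.
\end{equation}

\begin{lem}\label{angle}
The function $X$ has exactly $k$ zeros in $(0,y_*)$, and $(-1)^{k+1}\calG\to+\infty$ as $y\uparrow y_*$.
\end{lem}

\begin{lem}\label{jump}
For $a$ close to $a_0$, we have $n(a)=k$ if $a<a_0$ and $n(a)=k+1$ if $a>a_0$.
\end{lem}
For the proofs, see Subsections \ref{pf:angle} and \ref{pf:jump}.

\section{Proof of the theorems}\label{sec:proof}
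\subsection{Existence and uniqueness of Hunter solutions}
\begin{proof}[Proof of Theorem \ref{main}]
\begin{enumerate}[wide,label=\arabic*)]
\item Fix $k\geq1$ and let $a_k=\inf\{a>0:n(a)\geq k+1\}$. This lies in $[\frac13,\infty)$ by Lemmas \ref{basic}(c) and \ref{count}. Lower semicontinuity gives $n(a_k)\leq k$. Since $a_k$ is a limit of points where $n\geq k+1$, Lemma \ref{count}(b) shows that $n(a_k)=k$ and that $a_k$ gives a Hunter solution. Its index is $k$. Every Hunter solution has finite positive index by Lemma \ref{count}(a).

\item Let $a_0$ give any Hunter solution of index $k$. We claim that $n\geq k+1$ on $(a_0,\infty)$. Otherwise let $a'=\inf\{a>a_0:n(a)\leq k\}$. By Lemma \ref{jump}, $a'>a_0$, and by lower semicontinuity $n(a')\leq k$. Since $n\geq k+1$ on $(a_0,a')$, Lemma \ref{count}(b) shows that $a'$ gives a Hunter solution of index $k$. Lemma \ref{jump} then gives $n=k$ just to the left of $a'$, a contradiction.

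The claim implies that there is only one Hunter solution of index $k$, and that $a_k<a_{k+1}$. As $n$ is locally bounded, $a_k\to\infty$.

\item Lemmas \ref{local} and \ref{ext} give the unique extension, its analyticity at $0$ and $y_*$, and its limits at infinity. Away from these two points \eqref{ode} is a regular analytic system. The location of $y_*$ follows from Lemmas \ref{basic}(b) and \ref{bounds}(b). By Lemma \ref{ext}, neither $u$ nor $p-1$ vanishes on $[y_*,\infty)$.

\item It remains to count the zeros of $p-1$ in $(0,y_*)$. Put $\alpha_0=0$ and $\alpha_{k+1}=y_*$. Since $\dot p=2p(1-m)/\nu$, the function $p$ is strictly monotone on each $[\alpha_j,\alpha_{j+1}]$. We have $p(0)=0$. For $1\leq j\leq k+1$ we have $p(\alpha_j)-1=h(\alpha_j)$, which has the sign $(-1)^{j+1}$. So each of these $k+1$ intervals contains exactly one zero.\qedhere
\end{enumerate}
\end{proof}

\subsection{Counting the unstable modes}
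We use the following form of Sturm's oscillation theorem; see \cite{gst} or \cite[Chapter 14]{weidmann}. Let $H$ be a Sturm-Liouville operator which is bounded below and limit point at both endpoints. Let $\psi\not\equiv0$ be a real solution of $H\psi=\mu\psi$ which is square integrable near the left endpoint. Then the spectral subspace of $H$ for $(-\infty,\mu)$ has dimension equal to the number of interior zeros of $\psi$.

\begin{proof}[Proof of Theorem \ref{modes}]
Put $\kappa=\lambda-1$ and $\xi=-p^{-1}\int_0^y\delta\rho\,\bar y^2d\bar y$. The linearized continuity equation integrates to
\[
\delta\rho=-y^{-2}(p\xi)',\qquad \delta u=\kappa\xi+v\xi'-u'\xi.
\]
We insert this in the linearized momentum equation
\[
\lambda\,\delta u+v\,\delta u'+u'\delta u+(\delta\rho/\rho)'-2p\xi/y^2=0
\]
and use the derivative of the identity $vu'+p'/p=2(1-m)/y$. The result is
\begin{equation}\label{xi}
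\frac1p(p\nu\xi')'-2\kappa v\xi'-\kappa(\kappa+1)\xi+\frac{4m-2}{y^2}\xi=0.
\end{equation}
The Frobenius indices are $1,-2$ at $y=0$ and $0,-\kappa y_*$ at $y=y_*$. There are no other singular points in $[0,\infty)$. Hence, for $\Re\kappa\geq0$, $\lambda$ is an eigenvalue exactly when the solution of index $1$ at the origin is a multiple of the analytic solution of index $0$ at $y_*$. In particular eigenspaces are one-dimensional.

On $(0,y_*)$ put $\varphi=\int_0^yv/\nu$ and $\psi=e^{-\kappa\varphi}\xi$. Since $(pv)'=p$, equation \eqref{xi} becomes
\[
H\psi=-\kappa^2\psi,\qquad H\psi=-\frac\nu p(p\nu\psi')'-\nu\,\frac{4m-2}{y^2}\psi.
\]
On $L^2((0,y_*),p\,dy/\nu)$ this operator is bounded below. It is limit point at both ends, because $y^{-2}$ is not square integrable near $0$ and $1$ is not square integrable near $y_*$.

As $y\uparrow y_*$ we have $\varphi=-\frac{y_*}2\log(y_*-y)+O(1)$. For $\Re\kappa>0$, the two indices at $y_*$ therefore correspond to $|\psi|\asymp(y_*-y)^{\pm y_*\Re\kappa/2}$, and only the index $0$ gives a square integrable $\psi$. So $\lambda$ is an eigenvalue if and only if $-\kappa^2$ is an eigenvalue of $H$. This forces $\kappa>0$.

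Two solutions of \eqref{xi} of index $1$ at the origin are known. Time translation gives $\xi=u$ for $\kappa=0$, and differentiation in $a$ gives $\xi=-vX$ for $\kappa=-1$. Both have exactly $k$ zeros in $(0,y_*)$, the second by Lemma \ref{angle}. The oscillation theorem with $\mu=0$ and $\mu=-1$ shows that $H$ has exactly $k$ negative eigenvalues, all less than $-1$. These give $k$ eigenvalues $\lambda>2$.

Suppose that $\kappa\neq0$ is purely imaginary and gives an eigenvalue. Then $\Im(p\nu\psi'\bar\psi)$ is constant. It tends to $0$ at the origin and to $-y_*|\xi(y_*)|^2\Im\kappa\neq0$ at $y_*$, which is absurd.

Finally, if $0$ were an eigenvalue, then $X$ would be smooth up to $y_*$. By \eqref{linsys} and \eqref{calG}, $\calG$ would be bounded, contradicting Lemma \ref{angle}.
\end{proof}

\section{Deferred proofs from Section \ref{sec:shoot}}\label{sec:def2}
\subsection{Proof of Lemma \ref{local}}\label{pf:local}
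Consider a system of Briot-Bouquet type,
\begin{equation}\label{bb}
\frac{dA}{d\zeta}=f,\qquad \zeta\frac{dB}{d\zeta}=-cB+\zeta g,
\end{equation}
where $f,g,c$ are analytic in $(\zeta,A,B)$ near $(0,A_0,0)$ and $c_0=c(0,A_0,0)>0$. A solution tending to $(A_1,0)$ as $\zeta\to0$ is a fixed point of
\[
A(\zeta)=A_1+\int_0^\zeta f,\qquad B(\zeta)=\int_0^1\theta^{c_0-1}\big[(c_0-c)B+\zeta g\big](\theta\zeta)\,d\theta .
\]
Take $\eta$ small, and then $\zeta_0$ and $|A_1-A_0|$ much smaller than $\eta$. This map is a contraction of the ball of radius $\eta$ about $(A_0,0)$ in the supremum norm. This holds for continuous functions on $[0,\zeta_0]$ or $[-\zeta_0,0]$, and for bounded holomorphic functions on $|\zeta|<\zeta_0$. The fixed point has $B(0)=0$. We obtain an analytic solution, unique on each side, which depends analytically on $A_1$ and on any analytic parameters.

For (a), take $\zeta=\sqrt a\,y$, $A=\rho/a$ and $B=q-3$. Then
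\[
\zeta A_\zeta=A(w-2),\qquad \zeta B_\zeta=-qB+q(w-2),\qquad w-2=\frac{2(v^2-m)}{1-v^2},
\]
with $v^2=a^{-1}\zeta^2/q^2$ and $m=\zeta^2A/q$. This has the form \eqref{bb} with $c_0=3$, and the expansion of $q$ follows by substitution. We note for later use that the system is analytic in $a^{-1}$ up to and including $a^{-1}=0$.

For (b), since $\dot v=v(1-z)$ is close to $1$, we may use $\zeta=1-v$ as the independent variable. With $w=q-1+z$,
\[
\frac{dq}{d\zeta}=-\frac{qz}{v(1-z)},\qquad
\zeta\frac{dz}{d\zeta}=-\frac{1}{v(1-z)}\Big(\frac{2(1-w)z}{1+v}+\zeta\big(w(2w-h-2)-qz\big)\Big).
\]
This has the form \eqref{bb} with $(A,B)=(q,z)$ and $c_0=2-y_*$. Substitution gives $q=y_*+O(\zeta^2)$ and $z=(y_*-1)\zeta+O(\zeta^2)$. The function $y=qv$ has derivative $-y_*\neq0$ at $\zeta=0$. Setting $m=1-\nu w/2$, $\rho=m/(yv)$ and $u=v-y$ recovers an analytic solution of \eqref{ode}. The map $(y_*,\zeta)\mapsto(q,\zeta)$ is locally invertible, which gives \eqref{surface}.\qed

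\subsection{Proof of Lemma \ref{basic}}\label{pf:basic}
(a) Where $v\leq\frac12$ we have $\dot v\geq y-3v$, so $v$ is bounded below once $y$ is bounded away from $0$. For $y>1$ we have $\dot m/m\geq y-1$. If $y_e=\infty$, then eventually $m>1$ and $v'>1$, which is impossible. So $y_e<\infty$. The function $h$ is bounded, so $m$ has a positive limit $m_e$. Next,
\[
y\,(v+1/v)'=\frac{2(1-m)-\nu q}{v}
\]
is bounded near $y_e$. Hence $v$ has a limit, which is $1$ by maximality. If $m_e<1$, then $v+1/v$ would increase near $y_e$ while tending to its minimum value $2$.

(b) The pair $(m-1,u)$ solves the linear system $\dot m=-(m/v)u$, $\dot u=(2v/\nu)(m-1)$, and both components are negative near $0$. So the zeros are simple and alternate as stated. After $\alpha_j$, $|m-1|$ increases until the next zero of $u$. After $\beta_j$, $|u|$ increases until the next zero of $m-1$. If $m_e=1$, the last interval is therefore $(\beta_k,y_e)$, and $1-y_e=\lim u$ has the sign $(-1)^{k+1}$.

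(c) The value $a=\frac13$ gives the Friedman solution, with $y_e=3$. For $a<\frac13$ we have $q>3$ and $z>0$ near $0$. This persists by \eqref{zzero}, so $w>2$, $m<1$ and $y_e>3$. For $a>\frac13$ we have $q<3$ and $z<0$ near $0$, and this persists while $q>1$, again by \eqref{zzero}.

(d) We have $y(m/v)'=(w-1)m/v$. Wherever $m=v$, we have $w=2/(1+v)>1$. So the inequality $m>v$, which holds at $\alpha_1$, persists. It follows that $(ym-y^2/2)'=y(m/v-1)>0$ on $[\alpha_1,y_e)$. If $m_e=1$, this gives $|y_e-1|<|\alpha_1-1|$. As $0<\alpha_1<y_e$, we conclude that $y_e<2$.\qed

\subsection{Proof of Lemma \ref{amp}}\label{pf:amp}
If $u$ has no zero, then $m\geq1$ and $q>1$ for $y\geq\alpha_1$, and there is nothing to prove. So assume that $\beta_1$ exists. Between zeros of $u$ we use $x=\log m$ as the independent variable. By \eqref{lyap},
\[
\frac{dE}{dx}=1-q,\qquad \frac{dT}{dx}=3-q-2m.
\]

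\emph{Step 1: $E(\beta_1)\leq V(\frac97)$.} The function $\mu(\sigma)=9\sigma(3-\sigma)/(9\sigma+5)$ decreases from $\frac97$ to $0$ on $[1,3]$. For $0<m\leq\frac97$ let $\sigma=\mu^{-1}(m)$ and $\bar T=T_0(\sigma)$. Then
\[
\frac{d\bar T}{dx}-(3-\sigma-2m)=\frac{(\sigma-1)\mu}{\sigma\mu'}-(3-\sigma-2\mu)=\frac{4(3-\sigma)(3\sigma-5)^2}{(9\sigma+5)(9\sigma^2+10\sigma-15)}\geq0.
\]
On $(0,\beta_1)$ we have $q>1$, and $x$ increases from $-\infty$. Wherever $T>\bar T$ we have $T_0(q)>T_0(\sigma)$, hence $q>\sigma$ and $d(T-\bar T)/dx<0$. Since $T-\bar T\to0$ as $x\to-\infty$, we get $T\leq\bar T$ as long as $m\leq\frac97$.

If $m$ reaches $\frac97$ before $\beta_1$, then $E\leq V(\frac97)$ at that point, and $E$ is decreasing. Otherwise $E(\beta_1)=V(m(\beta_1))\leq V(\frac97)$. This completes the step.

\emph{Step 2: the intervals where $q<1$.} We use the values
\begin{gather*}
V(\tfrac97)<0.069,\qquad V(\tfrac67)>0.0225,\qquad T_0(0.85)<0.0126,\\
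V(e^{-0.1})<0.0097,\qquad 0.052<V(e^{0.22})<0.0522.
\end{gather*}
Let $\Phi(x)=0.0375+0.15x$ and $I=[-0.1,0.22]$. The concave function $\Phi(x)-V(e^x)$ exceeds $T_0(0.85)$ at both endpoints of $I$, and therefore on all of $I$.

A maximal interval with $q<1$ begins at a zero of $u$, where $x>0$ and $E=V<0.069<\Phi(0.22)$. Along it $x$ decreases. Thus $E<\Phi$ at the first point with $x\in I$. Suppose that later $E=\Phi$ with $x\in I$. Then $T_0(q)\geq T>T_0(0.85)$, so $q<0.85$ and $d(E-\Phi)/dx>0$. This is impossible at a first contact, because $x$ is decreasing. Hence $E<\Phi$ while $x\in I$, and $E<\Phi(-0.1)=0.0225$ if $x\leq-0.1$.

For $q\leq1$ we have $T\geq T_0(q)-\frac12h^2\geq0$. So $x\leq-0.1$ implies $V(m)<V(\frac67)$, and in all cases $m>\frac67$. Since $m$ increases where $q>1$, this bound holds for all $y\geq\alpha_1$.

Using $V(e^x)\geq x^2$ for $x\geq0$, the same estimates give $T=E-V<0.044$ wherever $q<1$. For $0\leq c\leq1$ the function $T_0(q)-\frac c2(1-q)^2$ decreases on $(0,1]$. It exceeds $0.046$ at $(q,c)=(0.55,1)$ and at $(q,c)=(\frac23,\frac37)$. The two lower bounds for $q$ follow.\qed

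\subsection{Proof of Lemma \ref{trap}}\label{pf:trap}
By Lemma \ref{amp}, $\nu w<\frac27$ and $q>\frac12$. For $\nu\geq\frac47$ this gives $w<\frac12$ and $\dot v=v(q-w)>0$, which is (a). At a zero $\beta_j$ with $j$ even we have $h=0$, $w>0$ and $r=1$, so (c) follows from \eqref{ell}.

While the solution is trapped, $z>0$, so $h$ increases and $w>h$. By (a), it can cease to be trapped only at a point where $r=\frac32\ell$. At such a point $r<1$, and \eqref{req} gives
\[
\dot r-\tfrac32\dot\ell=\tfrac12-\tfrac32z+(1-r)(1-w)(3\ell/\nu-1),\qquad z=rw<\tfrac37\,\ell/\nu.
\]
If $w\leq1$, then by \eqref{ell} this derivative is at least $\frac12-\frac{27}{56}>0$. If $w>1$, then $\nu<\frac27$, and Lemma \ref{basic}(d) gives $w-1<\nu/(1+v)^2<\frac2{21}$. By \eqref{ell} the derivative is then at least $\frac12-\frac{27}{70}-\frac2{21}\cdot\frac45>0$.

So the solution remains trapped, and $w$ and $h$ stay positive. On a Hunter solution with $y_*>1$, \eqref{surface} gives $r/\ell\to1$, which is incompatible with $r>\frac32\ell$.\qed

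\subsection{Proof of Lemma \ref{count}}\label{pf:count}
Since $v\to1$, an infinite sequence of zeros would contradict Lemma \ref{trap}(b),(c). So $n$ is finite. By Lemma \ref{local}(a) and the simplicity of the zeros, if $y_0<y_e$ is not a zero of $m-1$, then all nearby solutions have the same number of zeros in $(0,y_0)$. Hence $n$ is lower semicontinuous.

As $a\to\infty$, the solution converges on compact intervals of $\zeta=\sqrt a\,y$ to a solution of
\[
\dot m=m(q-1),\qquad \dot q=q(3-q-2m);
\]
see Subsection \ref{pf:local}. For this system $V(m)+T_0(q)$ is a proper Lyapunov function on $(0,\infty)^2$ with derivative $-h^2$. By LaSalle's principle the limiting solution tends to $(1,1)$. This point is a focus, with eigenvalues $\frac12(-1\pm i\sqrt7)$. So the limiting $m-1$ has infinitely many simple zeros, and $n(a)\to\infty$.

(a) A Hunter solution has $m_e=1$ and is never trapped. If it had $n=0$, then Lemma \ref{basic}(b),(c) would give $y_*>1$ and $z<0$, contradicting \eqref{surface}. Its index is $n(a)$ by Lemma \ref{basic}(b).

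Conversely, let $n(a)=k\geq1$ and $m_e=1$, and suppose that the solution is never trapped. Then $y_e<2$. If $k$ is even, then near $y_e$ we have $h,w>0$ and $r\leq\frac32\ell$. Hence $0<w\leq h/(1-\frac32\ell)$, and the right side tends to $y_e-1<1$. If $k$ is odd, then near $y_e$ we have $w<0$ and $v'>1$. So $\nu\geq y_e-y$, while $m-1=O(y_e-y)$.

In both cases $w$ and $z$ are bounded and $1-w\geq c>0$ near $y_e$. Therefore $\nu=O(y_e-y)$, and \eqref{weq} reads $\dot z=2(1-w)z/\nu+O(1)$. Suppose that $|z|\geq\eta>0$ at points arbitrarily close to $y_e$. From such a point on, $|z|$ would grow at the nonintegrable rate $c\eta/\nu$ or faster, contradicting boundedness. So $z\to0$, and Lemma \ref{local}(b) shows that the solution is a Hunter solution.

(b) Let $k=n(a_0)$, and fix $y_0$ very close to $y_e(a_0)$. We count the zeros of nearby solutions beyond $y_0$.

If $m_e>1$, then at $y_0$ these solutions have $m$ bounded away from $1$ and $1-v$ as small as we like. While $m\geq1$ we have $v'\geq1$, and $\dot m/m$ is bounded. So they reach $v=1$ before $m$ can fall to $1$, and $n=k$. If the solution for $a_0$ is trapped at some point, then nearby solutions are trapped at $y_0$, and again $n=k$. By (a), these two cases cover every solution with $k\geq1$ that is not a Hunter solution.

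There remains the bound $n\leq k+1$ when $m_e=1$. If $k$ is even, then $y_0>1$. Beyond $y_0$ we have $q>1$, so $m$ increases and crosses $1$ at most once. If $k$ is odd, then $\beta_k<y_0$ and $v^2>\frac37$ at $y_0$. A nearby solution which reaches $\beta_{k+1}$ is trapped there by Lemma \ref{trap}, so $\alpha_{k+2}$ does not exist.\qed

\section{Deferred proofs from Section \ref{sec:lin}}\label{sec:def3}
\subsection{Proof of Lemma \ref{bounds}}\label{pf:bounds}
(a) Consider any solution, and $y\geq\alpha_1$. At a zero of $z$ with $h\neq0$ we have $h=w<2$, so $y(hz)'=h^2(h-2)<0$ by \eqref{zzero}. Hence
\begin{equation}\label{hz}
\text{once $hz\leq0$ with $h\neq0$, we have $hz<0$ until the next zero of $u$.}
\end{equation}
On a Hunter solution $hz>0$ just before $y_*$, by \eqref{surface}. This proves (a).

(b) Suppose that $v^2\geq\frac37$ and $h<0$ at some point. A later zero of $u$ would trap the solution, by Lemma \ref{trap}. So the point lies in $(\beta_k,y_*)$, and by (a)
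\begin{equation}\label{lastodd}
w<h<0\quad\text{wherever $v^2\geq\tfrac37$ and $h<0$.}
\end{equation}
Thus $w>0$ and $v^2\geq\frac37$ imply $h\geq0$ for $y\geq\alpha_1$. As the solution is not trapped, $r\leq\frac32\ell\leq\frac98\nu\leq\frac9{14}$ there.

A first point after $\alpha_1$ with $w=\frac12$ would have $v^2>\frac37$, by Lemma \ref{trap}(a). At that point \eqref{weq} would give
\[
\dot w=\frac r{2\nu}+\frac r4-\frac34\leq\frac9{16}+\frac9{56}-\frac34<0,
\]
which is impossible. So $w<\frac12$. If $h_*>0$, then $w$ decreases to $h_*$ near $y_*$ by \eqref{surface}, and hence $h_*<\frac12$. Lemma \ref{amp} gives $h_*\geq-0.45$.

(c) On $(0,\alpha_1]$, Lemma \ref{basic}(c) gives $z<0$ and $0\leq w<h<2$. The inequality $w<2$ means $v^2<m$, so $K>3-2v^2>0$. For $y\geq\alpha_1$ we have $m>\frac67$ and $w<\frac12$, and we write
\[
K=3-2v^2+2(1+v^2)h-(2+v^4/m)w.
\]
If $v^2\leq\frac37$, then $h>-\frac13$, and $K>\frac{15}7-\frac{20}{21}-\frac12(2+\frac3{14})=\frac1{12}$. If $v^2>\frac37$, there are three cases.
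\begin{itemize}
\item If $h<0$, then \eqref{lastodd} and $h>-\frac12$ give $K>3-2v^2+2v^2h>0$.
\item If $h\geq0$ and $w\leq0$, then $K\geq1$.
\item If $h\geq0$ and $w>0$, then $r<\frac23$, so $h>w/3$. Hence
\[
K\geq1+w\big(-\tfrac43+\tfrac23v^2-\tfrac76v^4\big)\geq1-\tfrac12\cdot\tfrac{11}6>0.
\]
\end{itemize}
This covers all cases.\qed

\subsection{Proof of Lemma \ref{ext}}\label{pf:ext}
Just beyond $y_*$ we have $v>1$. The quantities $h$, $m-1$, $p-1$, $-u$ and $w=2(m-1)/(v^2-1)$ all have the sign of $h_*$ there. By \eqref{sys}, as long as $v>1$ these signs persist and $|m-1|$, $|p-1|$, $|u|$ increase.

If $h_*<0$, then $0<m<1$ and $v'>1$. If $h_*>0$, we use $y(m/v)'=(w-1)m/v$. Here $w<1$ at $y_*$, and $w=2/(1+v)<1$ at any later point with $m=v$. So $m<v$ persists. This gives $0<w<2/(1+v)<1$ and $\dot v>y-v>0$.

In both cases $v$ increases and $\dot u=-vw$ is bounded. Hence the solution is global and $u=O(\log y)$. Then $h=O(y^{-1}\log y)$, so $m$ has a positive finite limit and $w=O(y^{-2})$. It follows that $u$ and $\log p$ converge. The limit of $u$ is nonzero because $|u|$ increases.\qed

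\subsection{Proof of Lemma \ref{angle}}\label{pf:angle}
Write $(X,Y)=|(X,Y)|(\sin\vartheta,\cos\vartheta)$ with $\vartheta(0)=\frac\pi2$. By \eqref{linsys},
\begin{equation}\label{prufer}
\dot\vartheta=Q(\sin\vartheta,\cos\vartheta),\qquad Q(X,Y)=qY^2+\Big(q+\frac{2v^2w}\nu\Big)XY+\frac{2m}\nu X^2.
\end{equation}
For a nonvanishing curve $(X_i,Y_i)$ with angle $\vartheta_i$, put
\[
D_i=Y_i\dot X_i-X_i\dot Y_i-Q(X_i,Y_i).
\]
Then $\vartheta_i$ is a subsolution of \eqref{prufer} if $D_i\leq0$, and a supersolution if $D_i\geq0$. We use three such curves. They do not vanish because $h$ and $w$ have no common zero.

\emph{Step 1: a lower barrier.} Let $\epsilon=v^2/(2m)$ and $(X_1,Y_1)=(h-\epsilon w,\,z+\epsilon w)$, so that $X_1+Y_1=w$. Using $\dot\epsilon=\epsilon(2-2z-h)$ and \eqref{weq}, the errors in \eqref{linsys} are
\begin{align*}
R_1&:=\dot X_1-qY_1=-\epsilon\big((3-2z)w+\dot w\big),\\
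R_2&:=\dot w+\frac2\nu(mX_1+v^2wY_1)=\frac{2\epsilon w}\nu(m+v^2w).
\end{align*}
Inserting the first formula of \eqref{weq} for $\dot w$, and using Lemma \ref{bounds}(c), we obtain
\[
D_1=wR_1-X_1R_2=-\frac{\epsilon w^2}{\nu}K\leq0.
\]
At the origin $h=w=2$ and $\epsilon=1/(6a_0)<\frac12$. So we may take $\vartheta_1(0)\in(0,\frac\pi2)$, and then $\vartheta_1<\vartheta$ on $(0,y_*)$.

We have $\vartheta_1\equiv-\frac\pi4$ modulo $\pi$ exactly at the points $\alpha_j$. There $D_1=0$ and $Q(X_1,Y_1)=2X_1^2/\nu>0$, so $\dot\vartheta_1>0$. Hence $\vartheta_1(\alpha_j)=j\pi-\frac\pi4$. At $y_*$ the curve tends to $\frac12(h_*,h_*)$. Therefore
\begin{equation}\label{lower}
\liminf_{y\uparrow y_*}\vartheta\geq k\pi+\tfrac\pi4.
\end{equation}

\emph{Step 2: an upper barrier.} Let $N=h+2(m-1)=h-\nu w$ and $(X_2,Y_2)=(\nu h,-N)$. From $\dot N=qz+2mh$ and $\dot X_2=\nu qz-2v^2(1-z)h$ we get
\[
D_2=q\big(\nu^2zw+(2v^2+\nu)hN-N^2\big)=qv^2h^2\geq0.
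\]
Take $\vartheta_2(0)=\frac\pi2$. As $y\to0$, the right side of \eqref{prufer} tends to $3\cos^2\vartheta+3\sin\vartheta\cos\vartheta$, whose derivative at $\frac\pi2$ is $-3$. So for small $y$ the difference $\vartheta-\vartheta_2$ decreases wherever it is positive. It tends to $0$ at the origin, so it is nonpositive for small $y$, and then on all of $(0,y_*)$ by comparison.

The angle $\vartheta_2$ is a multiple of $\pi$ exactly at the points $\beta_j$, where it increases. Hence
\begin{equation}\label{upper}
\vartheta(\beta_k)\leq\vartheta_2(\beta_k)=k\pi,\qquad \vartheta<(k+1)\pi\quad\text{on }(0,y_*).
\end{equation}
Since $\vartheta$ also crosses multiples of $\pi$ only upward, \eqref{lower} and \eqref{upper} show that $X$ has exactly $k$ zeros.

\emph{Step 3: a second upper barrier for even $k$.} On $[\beta_k,y_*)$ let
\[
(X_3,Y_3)=\Big(\nu h+\frac{v^2h^2}m,\,-N\Big).
\]
The added term has $y(v^2h^2/m)'=(v^2h/m)\big(h(2-2z-h)+2qz\big)$. This gives $D_3=(v^2h/m)F$, where
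\begin{align*}
F&=mh(1-h)+qz(2\nu w-h)-hN(1-2w)-2v^2hw^2+2v^2h^2z/\nu\\
&=h\big((1-2w)(1+z)-hz\big)+\nu wq\big(\tfrac12h+2z\big)+2v^2h^2z/\nu.
\end{align*}
The second line uses $m=1-\nu w/2$, $N=h-\nu w$ and $v^2=1-\nu$. By Lemma \ref{bounds} we have $0\leq h<w<\frac12$ and $0<r\leq1$ on this interval, so
\[
F\geq hw\big(\tfrac12\nu q-hr\big).
\]
If $\nu\geq\frac47$, then $hr=wr(1-r)\leq\frac18<\frac12\nu q$. If $\nu<\frac47$, then $r\leq\frac98\nu$ and $h\leq q/3$, so $hr\leq\frac38\nu q$. Thus $D_3\geq0$.

With $\vartheta_3(\beta_k)=k\pi$, \eqref{upper} now gives $\vartheta\leq\vartheta_3$ on $[\beta_k,y_*)$. After $\beta_k$ we have $X_3>0$, and at $y_*$ the curve tends to $(h_*^2,-h_*)$. So $\vartheta_3\to(k+1)\pi-\arctan h_*$.

\emph{Step 4: the sign of $\calG$.} By \eqref{calG}, $\calG=-(2m/\nu)(X+bY)$ for a function $b(y)$ with $b\to h_*$. Put $\vartheta_0=k\pi-\arctan b$. Then $(-1)^{k+1}\calG$ is a positive multiple of $\sin(\vartheta-\vartheta_0)$. We claim that $\vartheta_0<\vartheta<\vartheta_0+\pi$ near $y_*$.

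The first inequality follows from \eqref{lower} and $|h_*|<\frac12$. For odd $k$ we have $b<0$, so the second follows from \eqref{upper}. For even $k$ we have $\vartheta_3-\vartheta_0\to\pi$, and we evaluate the right side of \eqref{calG} at $(X_3,Y_3)$. By \eqref{surface}, $z/\nu\to h_*/2$ and $q+qZ_q-vZ_v\to1+2h_*$. The value is therefore
\[
-2mh-2v^2w^2+\frac{2v^2hz}\nu+(q+qZ_q-vZ_v)N\longrightarrow-h_*(1-h_*)<0.
\]
So $\sin(\vartheta_3-\vartheta_0)>0$, and $\vartheta\leq\vartheta_3<\vartheta_0+\pi$ near $y_*$. This proves the claim.

Hence $(-1)^{k+1}\calG>0$ near $y_*$. Differentiating \eqref{Geq} in $a$ gives $\dot\calG=\Gamma\calG/\nu$. Since $1/\nu$ is not integrable at $y_*$, $|\calG|\to\infty$.\qed

\subsection{Proof of Lemma \ref{jump}}\label{pf:jump}
Choose $\eta\in(0,\frac12)$ so small that on the box
\[
|q-y_*|\leq\eta,\qquad |z|\leq\eta,\qquad 0\leq1-v\leq\eta
\]
we have $\Gamma>0$, $v^2>\frac37$ and $|w|<1$, and $w$ and $h$ have the sign of $h_*$. Let $\eta'\ll\eta$. Choose $y_0\in(\beta_k,y_*)$ at which $(q,v,z)$ is within $\eta'$ of $(y_*,1,0)$ and $(-1)^{k+1}\calG>0$. For $a\neq a_0$ close to $a_0$, both $m-1$ and $u$ have $k$ zeros before $y_0$. Moreover $G(y_0)\neq0$, and $hG(y_0)<0$ exactly when $a>a_0$.

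Inside the box $\dot v$ is bounded above and away from $0$. So while the solution stays there, $1-v\leq\eta'$ and $|q-y_*|=O(\eta')$. By \eqref{Geq}, $G$ keeps its sign, and $|G|$ would be unbounded if the solution stayed until $v=1$. Since $Z=O(\eta')$, the solution leaves the box at a point where $z=\eta\operatorname{sgn}G$. No new zero has appeared up to this point.

Let $a>a_0$, so that $hz<0$ at the exit point. Suppose that $m-1$ has no further zero. Then neither has $u$, and $hz<0$ persists by \eqref{hz}. As $w$ and $h$ have the same sign, $|w|<|h|$. So $w$ is bounded and $m_e=1$. The solution is never trapped, since otherwise $hz>0$ near $y_e$. By Lemma \ref{count}(a) it is a Hunter solution, which contradicts Lemma \ref{bounds}(a). Hence $n(a)\geq k+1$, and equality holds by Lemma \ref{count}(b).

Let $a<a_0$. If $k$ is even, then $r=\eta/w>\eta>\frac32\ell$ at the exit point. The solution is trapped, so $n(a)=k$. If $k$ is odd, then $z=-\eta$ at the exit point. While $z\leq-\eta$, $v$ increases and $h$ decreases, so $\nu\leq2\eta'$ and $-\frac12<h<0$. At any such point with $z=-\eta$, \eqref{weq} gives $\dot z\leq-\eta/\eta'+O(1)<0$. Thus $z\leq-\eta$ and $w<0$ up to $y_e$, and again $n(a)=k$.\qed

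\end{document}
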